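\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf Critical droplets and the largest eigenvalue\\ of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest eigenvalue of a real symmetric random band matrix of bandwidth $W$, indexed by a $d$-dimensional box or torus with $N$ sites. The entries may be Gaussian variables or random signs. This eigenvalue is known to stick to the edge of the semicircle law when $W^d\gg\log N$, and it can diverge when $W^d\ll\log N$. We determine its limit in the critical regime $W^d\asymp\log N$, and the exact exponential rate of its upper tail. Both are given by the free energy of the critical droplet of a non-local functional of Gates-Lebowitz-Penrose type. For the classical one dimensional band matrix we find the droplet and the limit in closed form. For $d\le5$ there are outliers whenever $W^d/\log N$ stays bounded, while for $d\ge6$ they disappear at a finite value of this ratio.
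\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 60B20, 60F10, 49J35, 82B26}

\section{Introduction}

\subsection{The matrices and the free energy functional}

Let $\Lambda$ be the box $\{1,\dots,L\}^d$ or the torus $(\Z/L\Z)^d$, and let $N=L^d$. Let $J\ge0$ be a bounded radial function on $\R^d$ which is non-increasing in $|x|$, is continuous at the origin, vanishes for $|x|>1$, and has $\int J=1$. Given an integer $W$, the {\em bandwidth}, put
$$k=W^d\ ,\qquad s_{ij}=k^{-1}J\big((i-j)/W\big)\ ,\qquad S=(s_{ij})_{i,j\in\Lambda}\ .$$
On the torus, $i-j$ is the shortest representative of the difference. The band matrix $H$ has entries
\begin{equation}\label{H}
H_{ij}=\sqrt{s_{ij}}\,X_{ij}\quad(i\ne j)\ ,\qquad H_{ii}=\theta\sqrt{s_{ii}}\,X_{ii}\ ,
\end{equation}
where $\theta\in[0,\sqrt2]$ is fixed. The variables $X_{ij}=X_{ji}$ are, up to this symmetry, independent copies of a variable $X$ of mean zero and variance one. We assume that $X$ is either Gaussian or bounded, and that
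\begin{equation}\label{sharp}
\Ex\, e^{tX}\le e^{t^2/2}\qquad\mbox{for all } t\in\R\ .
\end{equation}
Random signs and uniform variables are included. The {\em classical band matrix} is the case $d=1$, $J=\frac12 1_{[-1,1]}$.

The object of study is the largest eigenvalue $\lambda(H)$. When $1\ll W\ll L$, the spectral distribution of $H$ tends to the semicircle law on $[-2,2]$. This was shown for $d=1$ by Bogachev, Molchanov and Pastur \cite{BMP}, who also observed that the norm diverges if $W\ll\log N$. After work of Khorunzhiy \cite{Kh}, Sodin \cite{So} proved that the norm tends to $2$ if $W\gg\log N$. Bandeira and van Handel \cite{BvH} obtained the corresponding result for arbitrary sparsity patterns; see also \cite{ASTY}. These results identify $k\asymp\log N$ as the critical regime. To our knowledge the limit of $\lambda(H)$ in this regime has not been determined, even for the classical band matrix with Gaussian entries. The analogous problem for Erd\H os--R\'enyi graphs was solved in \cite{ADK,TY}, where each outlier comes from one vertex of large degree. We shall find that in a band matrix the mechanism is collective, and involves of the order of $k$ rows.

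The critical regime is governed by large deviations. For the GOE these were found by Ben Arous, Dembo and Guionnet \cite{BDG}, and Guionnet and Husson \cite{GH} extended the result to Wigner matrices satisfying (\ref{sharp}). Husson \cite{Hu} and Ducatez, Guionnet and Husson \cite{DGH} treated variance profiles that vary on the scale of the whole matrix, which for us means $W\asymp L$. These works are the closest to the present one. Our concern is with $W\ll L$, where the speed is $k$ rather than $N$, and the deviation takes place in a small part of $\Lambda$.

The answer will be given in terms of the functional
\begin{equation}\label{F}
\F_a(w)=\int_{\R^d}h(w(x))\,\dd x-\frac a2\ip{w}{Jw}\ ,\qquad h(s)=s-\log(1+s)\ ,
\end{equation}
where $0<a<1$, $Jw=J*w$, and $\ip\cdot\cdot$ is the $L^2$ pairing. It consists of a convex local free energy and an attractive Kac interaction, and so it is of Gates-Lebowitz-Penrose type.

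Carlen, Carvalho, Esposito, Lebowitz and Marra \cite{CCELM} showed how to obtain sharp bounds on droplets for such functionals, for which the co-area formula is not available. They slice a profile at a fixed level to separate the droplet from the background, cut the torus open where this costs little, and apply the Riesz rearrangement inequality in $\R^d$. We take all three steps from their paper. They used them for a minimum under a mass constraint, whereas we need the height of a barrier. What has to be added is the link between this barrier and the spectrum, and its evaluation.

Section 2 gives the heuristic argument and states the theorems. Sections 3 and 4 bound the cost of an outlier from above and from below. Section 5 contains the proofs of the theorems, and Section 6 discusses a question that remains open.

\section{The heuristic analysis}

For $E>2$, let $m=m(E)\in(0,1)$ be the smaller root of $m+1/m=E$, and let $a(E)=m(E)^2$. The integral
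$$\int_{\R^\Lambda}\exp\Big(-\frac12\ip{v}{(E-H)v}\Big)\dd v$$
is finite exactly when $\lambda(H)<E$. Think of $v$ as a configuration of real spins. Averaging over $H$ produces an attractive interaction between the squares $v_i^2$, since (\ref{sharp}) gives
\begin{equation}\label{ann}
\Ex\exp\Big(\frac12\ip v{Hv}\Big)\le\exp\Big(\frac14\ip{v^2}{Sv^2}\Big)\ ,\qquad v^2=(v_i^2)_{i\in\Lambda}\ .
\end{equation}
Write the local average of $v_i^2$ near the site $Wx$ as $m(1+w(x))$. Taking the entropy into account, one finds that a profile $w$ has weight $\exp(-\frac k2\F_a(w))$ relative to the uniform profile $w=0$. The uniform profile is only metastable, because $\F_a$ is unbounded below.

Now suppose that $\lambda(H)$ reaches $E$. Then $v$ can slide along the top eigenvector at no cost. Its profile moves along a ray $t\mapsto tw$, and passes over the maximum of $\F_a$ on this ray. The averaged weight of that passage can be small only because such matrices are rare. We therefore expect an outlier at $E$, in a given region of diameter ${\cal O}(W)$, to have probability about $e^{-kI(E)}$, where
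\begin{equation}\label{Gamma}
I(E)=\frac12\Gamma(a(E))\ ,\qquad \Gamma(a)=\inf_{w\in\mathcal A}\ \max_{t\ge0}\F_a(tw)\ ,
\end{equation}
and $\mathcal A$ is the set of non-negative, non-zero functions in $L^1(\R^d)$. As a check, use constant profiles on a torus of unit volume. This gives $\frac12\int_2^E\sqrt{y^2-4}\,\dd y$, which is the GOE rate.

Saddle point descriptions of band tails are familiar in the physics literature; see \cite{Ca}, and \cite{Si} for a non-rigorous analysis of the edge of band matrices.

\subsection{The reduced variational problem}

Following Nehari \cite{Ne}, we describe the maxima on rays by a constraint. Let
$$\mathcal N_a=\Big\{w\in\mathcal A:\ \int\frac{w^2}{1+w}=a\ip w{Jw}\Big\}\ ,\qquad g(s)=h(s)-\frac{s^2}{2(1+s)}\ .$$
Since $g'(s)=s^2/(2(1+s)^2)$, we have $g(s)\ge s^3/(6(1+s)^2)$. Given a level $\tau>0$, we slice $w$ into its background $w_\le=w1_{\{w\le\tau\}}$ and its core $w_>=w-w_\le$. For any $\varphi_1\in L^2$ and $\varphi_2\in L^1$, Young's inequality gives
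\begin{equation}\label{young}
\ip{\varphi_1+\varphi_2}{J(\varphi_1+\varphi_2)}\le\big(\|\varphi_1\|_2+J(0)^{1/2}\|\varphi_2\|_1\big)^2\ .
\end{equation}

\begin{lm}\label{ray}
{\rm (a)} For $w\in\mathcal A$, the function $t\mapsto\F_a(tw)$ increases up to a single point $t>0$, and then decreases to $-\infty$. The maximum is at $t=1$ exactly when $w\in\mathcal N_a$, and then $\F_a(w)=\int g(w)$. In (\ref{Gamma}) one may restrict to dyadic step functions of compact support.

{\rm (b)} For each $a_0<1$ there are $\tau,c,C>0$ such that, for $a\le a_0$ and $w\in\mathcal N_a$,
$$\|w_\le\|_2\le C\|w_>\|_1\ ,\qquad c\le\|w_>\|_1\le C\int g(w)\ .$$

{\rm (c)} The function $I$ is positive, continuous and strictly increasing on $(2,\infty)$, and tends to infinity with $E$.
\end{lm}

\noindent{\bf Proof:} (a) We have
$$\frac{\dd}{\dd t}\F_a(tw)=t\Big[\int\frac{w^2}{1+tw}-a\ip w{Jw}\Big]\ .$$
The bracket decreases strictly from $\|w\|_2^2-a\ip w{Jw}\in(0,\infty]$ to $-a\ip w{Jw}<0$. This gives the first two statements. Since $h$ is Lipschitz and $J$ is bounded, $\F_a$ is continuous in $L^1$, uniformly on bounded sets. By unimodality, $\Phi_w(a)=\max_t\F_a(tw)$ is then also continuous in $w$, which gives the last statement.

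(b) Choose $\tau$ with $a_0(1+\tau)<1$. The constraint and (\ref{young}) give
$$\|w_\le\|_2^2+\tau\|w_>\|_1\le a_0(1+\tau)\big(\|w_\le\|_2+J(0)^{1/2}\|w_>\|_1\big)^2\ .$$
Hence $\|w_\le\|_2\le C\|w_>\|_1$, so that $w_>\neq0$, and then $\tau\|w_>\|_1\le C\|w_>\|_1^2$. The remaining inequality follows from the lower bound on $g$.

(c) By (b), $\Gamma>0$. Let $w_a$ be the point of $\mathcal N_a$ on the ray through $w$. Then $-\Phi_w'(a)=\frac12\ip{w_a}{Jw_a}$. By (b) and (\ref{young}), this is at most $C\Phi_w(a)^2$ for $a\le a_0$. Since $h(s)\le s^2/(1+s)$, it is at least $\Phi_w(a)/a$. Thus $1/\Phi_w$ is Lipschitz on $(0,a_0]$ uniformly in $w$, and $a\Phi_w(a)$ is non-increasing. Both properties pass to $\Gamma$. Finally, $a(E)$ decreases continuously from $1$ to $0$. \qed

\subsection{Statements of the theorems}

There are about $N/k$ regions in which an outlier can be created, and $\log N$ has to be weighed against $kI(E)$. The first theorem says that this comparison is exact.

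\begin{thm}\label{thm1}
Let $W\to\infty$, $L/W\to\infty$ and $W^{-d}\log N\to\ell\in[0,\infty)$. Then for every $E>2$,
\begin{equation}\label{ldp}
\lim W^{-d}\log\Pp\big(\lambda(H)\ge E\big)=-\max\{I(E)-\ell,\,0\}\ .
\end{equation}
Moreover, $\lambda(H)$ converges in probability to
$$E_\ell=\inf\{E>2:\ I(E)>\ell\}\ .$$
The same statements hold for the operator norm $\|H\|$.
\end{thm}

The barrier is attained by a radial droplet. Since $h$ grows only linearly, we must allow for an atom at its center. For $\mu=w\,\dd x+\alpha\delta_0$ with $w,\alpha\ge0$, put $\F_a(\mu)=\int h(w)+\alpha-\frac a2\ip\mu{J\mu}$.

\begin{thm}\label{thm2}
For each $a\in(0,1)$ there is a non-zero measure $\mu=w\,\dd x+\alpha\delta_0$, with $w$ radial, non-increasing, integrable and exponentially decaying, such that
\begin{equation}\label{EL}
\F_a(\mu)=\Gamma(a)\qquad{\rm and}\qquad\frac w{1+w}=aJ\mu\quad{\rm a.e.}
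\end{equation}
If $aJ\mu(0)<1$, then $\alpha=0$.
\end{thm}

For the classical band matrix, (\ref{EL}) is the traveling wave equation of an integrable lattice, and everything can be computed.

\begin{thm}\label{thm3}
Let $d=1$ and $J=\frac12 1_{[-1,1]}$. Parametrize $E>2$ by $\kappa>0$ through
$$a=\frac{2\kappa}{\sinh2\kappa}\ ,\qquad E=\sqrt a+\frac1{\sqrt a}\ .$$
Then the infimum in (\ref{Gamma}) is attained at $w(x)=\sinh^2\kappa/\cosh^2(\kappa x)$, and
\begin{equation}\label{explicit}
I(E)=\frac{\sinh^2\kappa}{2\kappa}+\frac{\tanh\kappa}2-\kappa\ .
\end{equation}
Consequently, if $W/\log N\to b\in(0,\infty)$, then $\|H\|$ converges in probability to the value of $E$ at which (\ref{explicit}) equals $1/b$.
\end{thm}

For example, $b=1$ gives a limit of about $2.66$.

The last theorem decides when there are outliers at all. Let $\sigma^2=\int x_1^2J(x)\dd x$. For $d\le5$, let $K_d>0$ be the infimum of $(\|f\|_2^2+\|\nabla f\|_2^2)/\|f\|_3^2$ over non-zero $f\in H^1(\R^d)$.

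\begin{thm}\label{thm4}
If $d\le5$, then as $E\downarrow2$,
$$I(E)\sim\frac{K_d^3}{12}\Big(\frac{\sigma^2}2\Big)^{d/2}\big(4(E-2)\big)^{(6-d)/4}\ ,$$
and so $E_\ell>2$ for every $\ell>0$. If $d\ge6$, then $\ell_\star=\lim_{E\downarrow2}I(E)$ is strictly positive, and $E_\ell=2$ if and only if $\ell\le\ell_\star$.
\end{thm}

The exponent $(6-d)/4$ and the critical dimension $6$ are consistent with the results on edge fluctuations of Sodin \cite{So} and of Liu and Zou \cite{LZ}.

To prove Theorem~\ref{thm1} we need matching bounds on the cost $-k^{-1}\log\Pp(\lambda\ge E)$ in a region of diameter ${\cal O}(W)$. The upper bound comes from a trial profile. The lower bound has to cover every possible shape of the eigenvector.

\section{The upper bound}

\subsection{The small torus and the bulk contribution}

Fix an integer $M>4d$. Let $H^M$ be the matrix (\ref{H}) on the torus $(\Z/MW\Z)^d$, which has $n=M^dk$ sites, and let ${\cal T}_M=\R^d/M\Z^d$. Limits are taken as $W\to\infty$, and constants may depend on $M$.

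Divide ${\cal T}_M$ into dyadic cubes $B$ of side $\delta$, called {\em cells}. We write $i\in B$ if $i/W\in B$. The number of such sites is $n_B=(1+o(1))\delta^dk$. The {\em profile} of $v\in\R^n$ is the step function $q(v)$ on ${\cal T}_M$ which equals $n_B^{-1}\sum_{i\in B}v_i^2$ on $B$.

We use two standard facts. First, if $f$ is a convex $1$-Lipschitz function of the independent variables $X_{ij}$, then
\begin{equation}\label{conc}
\Pp(|f-\Ex f|\ge t)\le Ce^{-ct^2}\ ,
\end{equation}
with constants depending only on the law of $X$. This is Gaussian concentration in one case and Talagrand's inequality in the other \cite{Le}. Second, the moments of the expected spectral distribution converge to those of the semicircle law $\rho_{\rm sc}$, both for $H^M$ and, if $L/W\to\infty$, for $H$. This is Wigner's count of trees, as in \cite{BMP}.

For $z>2$ and $m=m(z)$, let $\gamma$ be the law of $n$ independent centered Gaussian variables of variance $m$, and put
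$$Y(v)=\exp\Big(\frac12\ip v{H^Mv}-\frac m2|v|^2+\frac{nm^2}4\Big)\ .$$
If $\lambda(H^M)<z$, then $Y\dd\gamma$ is proportional to the centered Gaussian law with covariance $(z-H^M)^{-1}$. The next lemma says that its total mass and its mean profile are insensitive to events of probability $e^{-{\cal O}(k)}$. The method is that of \cite{GZ}.

\begin{lm}\label{bulk}
Fix $\delta$, $\e>0$, $\eta>0$ and $z>2+\eta$. For large $W$ there is an event ${\cal G}$ with $\Pp({\cal G}^c)\le Ce^{-ck^2}$ such that, on ${\cal G}\cap\{\lambda(H^M)\le z-\eta\}$,
$$\Big|\log\int Y\dd\gamma\Big|\le\e k\ ,\qquad\Big|\frac1{n_B}\sum_{i\in B}(z-H^M)^{-1}_{ii}-m\Big|\le\e\quad\mbox{for every cell }B\ .$$
\end{lm}

\noindent{\bf Proof:} Let $\phi$ be a convex $C^2$ function, with $\phi'$ and $\phi''$ bounded, which equals $-\log(z-y)$ for $y\le z-\eta$. Let $P$ be the projection onto the coordinates in $B$. For each $t$, $\tr\phi(H^M+tP)$ is a convex function of the $X_{ij}$, with Lipschitz constant $C\sqrt{n/k}\le C$. By (\ref{conc}), it deviates from its mean by more than a fixed multiple of $k$ with probability at most $Ce^{-ck^2}$.

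The second derivative in $t$ is bounded by $n\|\phi''\|_\infty$. Hence a difference quotient with a small fixed $t$ approximates $\tr P\phi'(H^M)$ to within an arbitrarily small multiple of $k$, and this quantity is concentrated in the same sense.

It remains to compute the means. We have $\int\phi\,\dd\rho_{\rm sc}=\log m-m^2/2$ and $\int\phi'\dd\rho_{\rm sc}=m$. By translation invariance, $\Ex\,\phi'(H^M)_{ii}$ does not depend on $i$, so it tends to $m$. Finally, if $\lambda(H^M)\le z-\eta$, then $\phi'(H^M)=(z-H^M)^{-1}$ and
$$\log\int Y\dd\gamma=\frac12\tr\phi(H^M)-\frac n2\Big(\log m-\frac{m^2}2\Big)\ .\eqno\qed$$

\subsection{A good trial profile}

\begin{prop}\label{up}
Let $\eta>0$ and $E>2+3\eta$. For all sufficiently large $M$,
$$\liminf k^{-1}\log\Pp\big(\lambda(H^M)\ge E-\eta\big)\ge-I(E+2\eta)-\eta\ .$$
\end{prop}

We shall tilt the law of $H^M$ in the direction of a random vector. This device is due to Guionnet and Husson \cite{GH}; here the vector is given the profile of a droplet.

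Put $z=E+2\eta$, $m=m(z)$ and $a=m^2$. Choose a dyadic step function $w_0\in{\cal A}$ of compact support with $\max_t\F_a(tw_0)\le\Gamma(a)+\eta$. Take $M$ so large that its support fits in a cube of side $M-2$, and regard it as a function on ${\cal T}_M$.

For $q=m(1+tw_0)$, consider the top eigenvalue of $\sqrt q\,J\sqrt q$ on $L^2({\cal T}_M)$. It is continuous in $t$, equals $m<1$ at $t=0$, and tends to infinity with $t$. We fix $t$ so that it equals $1/m(E)$, and put $w=tw_0$. Then
\begin{equation}\label{trial}
\F_a(w)\le\Gamma(a)+\eta\ .
\end{equation}

Let $\gamma_q$ be the law of independent centered Gaussian variables $v_i$ with variances $q(i/W)$. Define a joint law of $(v,H^M)$ by
$$\dd\Q=\exp\Big(\frac12\ip v{H^Mv}-\Psi(v)\Big)\dd\gamma_q\,\dd\Pp\ ,\qquad\Psi(v)=\log\Ex\exp\Big(\frac12\ip v{H^Mv}\Big)\ge0\ .$$

\subsection{The position of the outlier}

The following is a finite rank perturbation argument of a standard kind; compare \cite{BN}. It uses Proposition~\ref{low}, whose proof does not depend on Proposition~\ref{up} or on this lemma.

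\begin{lm}\label{bbp}
For all sufficiently large $M$, $\Q(|\lambda(H^M)-E|\le\eta)\to1$.
\end{lm}

\noindent{\bf Proof:} We may assume that $\max_i|v_i|\le\log k$. Given $v$, the entries are independent, and for $i\ne j$ the law of $X_{ij}$ is tilted by $e^{t_{ij}X}$, where $t_{ij}=\sqrt{s_{ij}}v_iv_j={\cal O}(k^{-1/2}\log^2k)$. We claim that there is a coupling in which
\begin{equation}\label{dec}
H^M=H^0+DSD+R\ ,\qquad D={\rm diag}(v)\ ,
\end{equation}
where $H^0$ has law $\Pp$ and is independent of $v$, and $\|R\|\to0$ in probability.

In the Gaussian case the tilt is a shift, and $R$ is diagonal with entries $o(1)$. In the bounded case, couple each tilted variable to an untilted one so that they differ with probability ${\cal O}(k^{-1/2}\log^2k)$. The diagonal entries of $R$ are then ${\cal O}(k^{-1/2})$. The tilted mean is $t_{ij}+{\cal O}(t_{ij}^2)$, so the other entries of $R$ have means ${\cal O}(k^{-3/2}\log^4k)$, and these form a matrix of norm $o(1)$. For a matrix $U$ with independent centered entries, Lata\l a's theorem \cite{La} states that
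$$\Ex\|U\|\le C\Big[\max_i\Big(\sum_j\Ex U_{ij}^2\Big)^{1/2}+\max_j\Big(\sum_i\Ex U_{ij}^2\Big)^{1/2}+\Big(\sum_{i,j}\Ex U_{ij}^4\Big)^{1/4}\Big]\ .$$
Apply this to the centered upper triangle of $R$. All three terms tend to zero, because $\sum_js_{ij}\le C$ and $\sum_{i,j}s_{ij}^2\le C$. This proves the claim.

Take $\delta$ so small that $q$ is constant on cells. Let $\bar J$ be the kernel obtained by averaging $J(x-x')$ over each pair of cells, and let $\bar S_{ij}=k^{-1}\bar J(i/W,j/W)$. Since $J$ is Riemann integrable, the expected squared Hilbert--Schmidt norm of $D(S-\bar S)D$ is at most $C\|J-\bar J\|^2_{L^2({\cal T}_M^2)}+o(1)$. This can be made arbitrarily small by the choice of $\delta$. It therefore suffices to show that, for small $\delta$, $\lambda(H^0+D\bar SD)$ lies within $\eta/2$ of $E$ with probability tending to one.

Let $V$ be the matrix whose columns are the normalized restrictions of $v$ to the cells. Then $D\bar SD=VKV^T$, where $K$ converges in probability to the matrix of the finite rank operator $\sqrt q\,\bar J\sqrt q$. As $\delta\to0$, the top eigenvalue of this operator tends to $1/m(E)$.

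By Proposition~\ref{low}, if $M$ is large then $\lambda(H^0)<E-\eta$ with probability tending to one. For $y=E\pm\eta/2$, the matrix $G=(y-H^0)^{-1}$ is then positive and bounded. Given $H^0$, the quadratic forms of $G$ in the restrictions of $v$ have variance ${\cal O}(k)$. Hence, by Lemma~\ref{bulk}, $V^TGV$ converges in probability to $m(y)$ times the identity.

Now $\lambda(H^0+VKV^T)<y$ if and only if all eigenvalues of $KV^TGV$ are less than one. Since $m(E+\eta/2)<m(E)<m(E-\eta/2)$, for small $\delta$ this holds for the larger value of $y$ and fails for the smaller one, with probability tending to one. \qed

\subsection{Computation of the cost}

\noindent{\bf Proof of Proposition~\ref{up}:} Fix $\e>0$. Let ${\cal V}$ be the set of $v$ such that $\max_i|v_i|\le\log k$, and such that each of $|v|^2$, $\ip{v^2}{Sv^2}$ and $\log(\dd\gamma_q/\dd\gamma)(v)$ is within $\e k$ of its $\gamma_q$-mean. These quantities have variance ${\cal O}(k)$, so $\gamma_q({\cal V})\to1$. Up to $o(k)$, their means are
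$$km\Big(M^d+\int w\Big)\ ,\qquad ka\Big(M^d+2\int w+\ip w{Jw}\Big)\ ,\qquad\frac k2\int h(w)\ .$$
Since $\log\Ex e^{tX}=t^2/2+{\cal O}(|t|^3)$, we also have $\Psi(v)=\frac14\ip{v^2}{Sv^2}+o(k)$ on ${\cal V}$. Therefore, for $v\in{\cal V}$ and large $W$,
\begin{equation}\label{dens}
\exp\Big(\frac12\ip v{H^Mv}-\Psi(v)\Big)\frac{\dd\gamma_q}{\dd\gamma}(v)\le Y(v)\exp\Big(\frac k2\F_a(w)+3\e k\Big)\ .
\end{equation}

Let $A={\cal G}\cap\{|\lambda(H^M)-E|\le\eta\}$. By the Schwarz inequality and (\ref{ann}), $\Q({\cal V}\times{\cal G}^c)\le e^{Ck}\Pp({\cal G}^c)^{1/2}\to0$. With Lemma~\ref{bbp}, this gives $\Q({\cal V}\times A)\to1$. On the other hand, (\ref{dens}) and Lemma~\ref{bulk} give
$$\Q({\cal V}\times A)\le\Pp(A)\exp\Big(\frac k2\F_a(w)+4\e k\Big)\ .$$
Use (\ref{trial}) and let $\e\to0$. \qed

\section{The lower bound}

There are three steps. We confine an outlier to a cube of side $MW$. We compare the barrier on ${\cal T}_M$ with the barrier on $\R^d$. Then we show that an outlier forces the spins to cross the barrier.

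\subsection{Localization in cubes}

Let $Q$ be a lattice cube of side $MW$, and let $H_Q$ be the matrix (\ref{H}) on $Q$, with no periodic identification. The next lemma is a version of the IMS localization formula.

\begin{lm}\label{loc}
Given $\e,C_0>0$, the following holds for all large $M$. If $\Lambda$ is a box or torus with $L\ge(M+2)W$, then for every $E$,
$$\Pp\big(\lambda(H)\ge E+\e\big)\le2^dN\,\Pp\big(\lambda(H_Q)\ge E\big)+Ne^{-C_0k}\ .$$
Also, $\Pp(\|H\|\ge t)\le N\exp(Ck-ct^2k)$, with $c,C$ depending only on $J$ and $d$.
\end{lm}

\noindent{\bf Proof:} We start with the last statement. Divide $\Lambda$ into boxes with sides between $W$ and $2W$. Each box interacts with at most $3^d$ boxes, so $\|H\|$ is at most $3^d$ times the largest norm of the corresponding blocks. For fixed unit vectors, the bilinear form of a block is sub-Gaussian with variance parameter $C/k$. A union bound over the blocks, and over $\frac14$-nets of the two unit spheres, gives the estimate.

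Next, let $H'_{ij}=H_{ij}\prod_{r=1}^d(1-|i_r-j_r|/(MW))$. Summing over the translates $Q'$ of $Q$ that meet $\Lambda$, we have for every unit vector $e$
$$\ip e{H'e}=\frac1{|Q|}\sum_{Q'}\ip{1_{Q'}e}{H1_{Q'}e}\ ,\qquad\frac1{|Q|}\sum_{Q'}|1_{Q'}e|^2=1\ .$$
So $\lambda(H')$ is at most the largest eigenvalue of the restriction of $H$ to some $Q'\cap\Lambda$. There are at most $2^dN$ such restrictions, and each is distributed as a principal submatrix of $H_Q$. The entries of $H-H'$ are those of $H$ multiplied by deterministic factors in $[0,d/M]$. The argument of the first paragraph thus gives $\Pp(\|H-H'\|\ge\e)\le N\exp(Ck-cM^2\e^2k)$. \qed

\subsection{Unwrapping the torus}

Replacing $v^2$ by its profile requires a slightly larger kernel. For $0<\beta<1$, let $J_\beta(x)=(1+\beta)J(x/(1+\beta))$. Then
\begin{equation}\label{dil}
J(x)\le J_\beta(x')\qquad\mbox{whenever $|x-x'|$ is small enough, depending only on $\beta$.}
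\end{equation}
Indeed, choose $r>0$ such that $J(0)\le(1+\beta)J$ on the ball of radius $r$. This settles the case $|x'|\le r$. If $|x'|>r$ and $|x-x'|\le\beta r/2$, then $|x|\ge|x'|/(1+\beta)$.

Let $\F^\beta_a$ be the functional (\ref{F}) on ${\cal T}_M$, with $J_\beta$ in place of $J$.

\begin{lm}\label{unwrap}
Suppose that $a^*=a(1+\beta)^{d+1}/(1-2d/M)<1$. On the ray through any non-negative, non-zero function in $L^1({\cal T}_M)$ there is a point $w$ with
$$\F_a^\beta(w)\ge\Gamma(a^*)\qquad{\rm and}\qquad\int w\le C/a\ ,$$
where $C$ depends only on $M$ and $J$.
\end{lm}

\noindent{\bf Proof:} Let $w$ maximize $\F_a^\beta$ on the ray. We open the torus as in \cite{CCELM}. Cut it along $d$ coordinate hyperplanes through a uniformly chosen point, and extend $w$ by zero to a function $\widetilde w$ on $\R^d$. Two points at distance at most $2$ are separated by the cut with probability at most $2d/M$. So for some position of the cut,
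$$\ip{\widetilde w}{J_\beta\widetilde w}_{\R^d}\ge(1-2d/M)\ip w{J_\beta w}_{{\cal T}_M}\ .$$
With $\widehat w(x)=\widetilde w((1+\beta)x)$, this gives $\F_a^\beta(tw)\ge(1+\beta)^d\F_{a^*}(t\widehat w)$ for all $t\ge0$. Maximizing over $t$ proves the first inequality.

Since $J_\beta\ge J$ is bounded below near the origin, the Schwarz inequality over a partition into small cubes gives $\ip w{J_\beta w}\ge c(\int w)^2$. Hence $0\le\F_a^\beta(w)\le\int w-\frac{ac}2(\int w)^2$, which is the second inequality. \qed

\subsection{Crossing the barrier}

\begin{prop}\label{low}
If $E>2$ and $a(E)<1-2d/M$, then
$$\limsup k^{-1}\log\Pp\big(\lambda(H^M)\ge E\big)\le-\frac12\,\Gamma\Big(\frac{a(E)}{1-2d/M}\Big)\ .$$
\end{prop}

\noindent{\bf Proof:} The net argument in Lemma~\ref{loc} gives an $E_1$ with $\Pp(\lambda(H^M)\ge E_1)\le e^{-(I(E)+1)k}$ for large $W$. Below, $C$ depends only on $M$, $J$ and $E_1$.

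Fix a small $\beta$, and let $\Gamma^*$ be the value of $\Gamma$ at $a(E)(1+\beta)^{d+1}/(1-2d/M)$. Take $\delta$ so small that (\ref{dil}) applies when $|x-x'|\le2\sqrt d\,\delta$. Fix a small $\eta$, and cover $[E,E_1]$ by finitely many intervals $[E',E'+\eta]$ with $E\le E'\le E_1$. For one such interval, put $z=E'+2\eta$, $m=m(z)$ and $a=m^2\le a(E)$. For a small $\e>0$, let
$$A={\cal G}\cap\{E'\le\lambda(H^M)\le E'+\eta\}\ .$$

Let ${\cal K}$ be the compact set of functions $w\ge0$, constant on cells, with $\F_a^\beta(w)\ge\Gamma^*$ and with $\int w$ obeying the bound of Lemma~\ref{unwrap}. Let ${\cal S}$ be the set of $v$ such that $\|q(v)-m(1+w)\|_\infty\le3\e$ for some $w\in{\cal K}$. The set ${\cal S}$ is deterministic. We estimate $\int_{\cal S}Y\dd\gamma$ in two ways.

\smallskip
\noindent{\em The estimate on $A$.} Fix a matrix in $A$. By Lemma~\ref{unwrap}, there is a top eigenvector $e$, suitably scaled, with $q(e)=mw$ for some $w\in{\cal K}$. In particular $|e|^2\le Ck$.

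Let $\nu$ be the centered Gaussian law with covariance $(z-H^M)^{-1}\le1/\eta$. Under $\nu$, the values of $q(v)$ have variance ${\cal O}(1/k)$, and the sums $\sum_{i\in B}v_ie_i$ have variance ${\cal O}(k)$. By Lemma~\ref{bulk}, with $\nu$-probability at least $\frac12$,
$$\|q(v)-m\|_\infty\le2\e\qquad{\rm and}\qquad\Big|\sum_{i\in B}v_ie_i\Big|\le k^{3/4}\quad\mbox{for all }B\ .$$
For such $v$ we have $v+e\in{\cal S}$. The ratio of the densities of $\nu$ at $v+e$ and at $v$ is
$$\exp\Big(-\big(z-\lambda(H^M)\big)\Big(\ip ve+\frac12|e|^2\Big)\Big)\ge e^{-C\eta k-o(k)}\ .$$
Since $Y\dd\gamma$ is proportional to $\nu$, Lemma~\ref{bulk} gives, uniformly on $A$,
\begin{equation}\label{que}
\int_{\cal S}Y\dd\gamma\ge e^{-C\eta k-\e k-o(k)}\ .
\end{equation}

\noindent{\em The estimate on average.} For $v\in{\cal S}$, write $q(v)=m(1+w_v)$. By (\ref{dil}),
$$\ip{v^2}{Sv^2}\le(1+o(1))\,k\ip{q(v)}{J_\beta q(v)}\ .$$
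Since $\int J_\beta=1+{\cal O}(\beta)$ and $\int|w_v|\le C$, (\ref{ann}) gives
$$\Ex\,Y(v)\le\exp\Big(\frac{ka}4\ip{w_v}{J_\beta w_v}+C\beta k+o(k)\Big)\ .$$
By Cram\'er's theorem, under $\gamma$ the finite dimensional vector $w_v$ satisfies a large deviation principle with speed $k$ and rate function $\frac12\int h(w)$. On ${\cal S}$ it ranges over a compact set, which shrinks to ${\cal K}$ as $\e\to0$. Therefore
\begin{equation}\label{ave}
\limsup k^{-1}\log\Ex\int_{\cal S}Y\dd\gamma\le-\frac12\Gamma^*+C\beta+r(\e)\ ,
\end{equation}
where $r(\e)\to0$ as $\e\to0$.

\smallskip
Markov's inequality, (\ref{que}) and (\ref{ave}) now bound $\Pp(A)$, and $\Pp({\cal G}^c)$ is negligible. Letting $\e\to0$ and summing over the intervals, we obtain
$$\limsup k^{-1}\log\Pp\big(\lambda(H^M)\ge E\big)\le-\frac12\Gamma^*+C\beta+C\eta\ .$$
Let $\eta\to0$ and $\beta\to0$, and use the continuity of $\Gamma$. \qed

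\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{thm1}}

Let $p_M(E)=\Pp(\lambda(H_Q)\ge E)$. We claim that
\begin{equation}\label{pM}
\lim_{M\to\infty}\ \limsup_{W\to\infty}\big|k^{-1}\log p_M(E)+I(E)\big|=0\ .
\end{equation}
The matrix $H_Q$ is a principal submatrix of $H^{M+2}$, so Proposition~\ref{low} bounds $p_M(E)$ from above. Lemma~\ref{loc}, applied to $H^{M+2}$ with $C_0>I(E+1)+1$, and Proposition~\ref{up} bound it from below. Since $I$ is continuous, the two bounds agree as $M\to\infty$.

Lemma~\ref{loc} and (\ref{pM}) give the upper bound on the probability in (\ref{ldp}). For the lower bound, note that $\Lambda$ contains $N_0=\lfloor L/(MW)\rfloor^d$ disjoint translates of $Q$, and that $k^{-1}\log N_0\to\ell$. The corresponding principal submatrices are independent, so
$$\Pp(\lambda(H)\ge E)\ge1-(1-p_M(E))^{N_0}\ge1-e^{-N_0p_M(E)}\ .$$
This proves (\ref{ldp}). It also shows that $\Pp(\lambda(H)\ge E)$ tends to $1$ if $I(E)<\ell$, while (\ref{ldp}) shows that it tends to $0$ if $I(E)>\ell$.

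When $E_\ell=2$ we also need a lower bound on $\lambda(H)$. By the semicircle law, $\Pp(\lambda(H)>2-\e)$ is bounded away from zero. Since $\lambda(H)$ is convex and $Ck^{-1/2}$-Lipschitz in the $X_{ij}$, (\ref{conc}) gives $\Pp(\lambda(H)>2-2\e)\to1$.

Finally, $-H$ satisfies the same hypotheses as $H$, and $\|H\|=\max\{\lambda(H),\lambda(-H)\}$. \qed

\subsection{Proof of Theorem~\ref{thm2}}

Consider the class of non-zero measures $\mu=w\,\dd x+\alpha\delta_0$ with $w,\alpha\ge0$ and $\int h(w)<\infty$. For these, $w\in L^1+L^2$, so that $Jw$ is bounded and continuous. The function $t\mapsto\F_a(t\mu)$ is unimodal, by the computation in Lemma~\ref{ray}(a).

Cut off $w$ at a large radius, and spread the atom over a small ball. This gives elements of ${\cal A}$ along whose rays $\F_a$ converges to $\F_a(t\mu)$, locally uniformly in $t$. Hence
\begin{equation}\label{relax}
\max_t\F_a(t\mu)\ge\Gamma(a)
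\end{equation}
throughout this class.

For $w\in{\cal A}$, let $w^*$ be its symmetric decreasing rearrangement. The Riesz rearrangement inequality \cite{LL} gives $\ip w{Jw}\le\ip{w^*}{Jw^*}$, and so $\F_a(tw^*)\le\F_a(tw)$ for all $t$. There is therefore a sequence of radial non-increasing $w_j\in{\cal N}_a$ with $\F_a(w_j)\to\Gamma(a)$.

By Lemma~\ref{ray}(b), the cores of the $w_j$ lie in a fixed ball, and their masses are bounded above and below. The backgrounds are bounded in $L^2$, so $w_j(x)\le C|x|^{-d/2}$ outside a fixed ball. By Helly's theorem, along a subsequence, $w_j\to w$ almost everywhere and $w_j\,\dd x\to\mu=w\,\dd x+\alpha\delta_0$ vaguely. The limit is non-zero, and $\int h(w)<\infty$ by Fatou's lemma.

Fix $t$, and split $w_j$ at a large radius $R$ into an inner and an outer part. The outer part has $\F_a(tw_j^{\rm out})\ge0$, because $h(s)\ge as^2/2$ for small $s$. The interaction of the two parts is at most $Ct^2R^{d-1}R^{-d}$. Therefore
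$$\F_a(tw_j^{\rm in})\le\F_a(w_j)+Ct^2/R\ .$$
The left side converges to $\F_a(t\mu1_{\{|x|\le R\}})$. Indeed, the functions $\log(1+tw_j)$ are uniformly integrable on the ball, and $J(x-x')$ is continuous $\mu\otimes\mu$-almost everywhere. Letting $R\to\infty$, we get $\F_a(t\mu)\le\Gamma(a)$. Thus equality holds in (\ref{relax}). We multiply $\mu$ by a constant so that the maximum is at $t=1$.

Let $\mu'$ be one of $1_A\,\dd x$, $-w1_A\,\dd x$ or $-\alpha\delta_0$, where $A$ is a bounded measurable set. For small $s>0$, let $t_s$ be the maximum point on the ray through $\mu+s\mu'$. Then $t_s\to1$ as $s\to0$, and by (\ref{relax}),
$$\F_a(t_s(\mu+s\mu'))\ge\Gamma(a)\ge\F_a(t_s\mu)\ .$$
So the derivative of $\F_a$ at $\mu$ in the direction $\mu'$ is non-negative. The first two choices of $\mu'$ give the equation in (\ref{EL}). The third gives $aJ\mu(0)\ge1$ if $\alpha>0$.

For large $r=|x|$, the equation and monotonicity give $w(r)\le a(1+w(r))\,w(r-1)\le\frac{1+a}2w(r-1)$. Hence $w$ decays exponentially. \qed

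\subsection{Proof of Theorem~\ref{thm3}}

For a solution $w\in{\cal A}$ of (\ref{EL}) with no atom, write $\rho=1+w$ and $u=w/\rho=aJw$. Then $w\in{\cal N}_a$, $\int u=a\int w$ and $wu=w-u$. Hence
\begin{equation}\label{energy}
\F_a(w)=\frac12\Big(1+\frac1a\Big)\int u-\int\log\rho\ .
\end{equation}

The function in the theorem is such a solution. For it,
$$u=aJw=\frac{2\sinh^2\kappa}{\cosh2\kappa x+\cosh2\kappa}\ ,\qquad\rho=\frac{\cosh\kappa(x+1)\,\cosh\kappa(x-1)}{\cosh^2\kappa x}\ ,$$
so that $\int u=2\tanh\kappa$ and $\int\log\rho=2\kappa$. Its free energy (\ref{energy}) is twice the right side of (\ref{explicit}). This number is positive, and it is an upper bound for $\Gamma(a)$.

Now let $\mu$ be the droplet of Theorem~\ref{thm2}. The function $J\mu(x)=\frac12\mu([x-1,x+1])$ is Lipschitz near $0$. If $aJ\mu(0)\ge1$, then (\ref{EL}) gives $1/(1+w(x))\le C|x|$ near $0$, which contradicts the integrability of $w$. So $aJ\mu(0)<1$ and $\alpha=0$. Since $Jw$ is largest at $0$, (\ref{EL}) shows that $w$ is bounded, and then that it is smooth. The following lemma, integrated over $x\in[0,1]$, shows that its free energy (\ref{energy}) is at least that of the explicit solution, and so completes the proof. \qed

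\begin{lm}\label{sum}
Let $w\in{\cal A}$ be a smooth, even, exponentially decaying solution of $u=aJw$. For each $x$ there is an integer $j\ge1$ such that
$$\sum_{n\in\Z}\log\rho(x+n)=2j\kappa\ ,\qquad\sum_{n\in\Z}u(x+n)=2j\tanh\kappa\ .$$
\end{lm}

We first explain the idea. Write $\phi_\pm(x)=\phi(x\pm1)$. Differentiating $u=aJw$ gives
\begin{equation}\label{wave}
(1/\rho)'=-\frac a2(\rho_+-\rho_-)\ .
\end{equation}
This is the equation for a traveling wave of the modified form of the Kac--van Moerbeke lattice \cite{KvM}. We use the scattering method for such lattices \cite{Fl,KvM}. A traveling wave turns out to be reflectionless, and its speed fixes the position of its bound states. The two identities are then trace formulas.

\medskip
\noindent{\bf Proof of Lemma~\ref{sum}:} For ${\rm Re}\,\zeta\le0$, put $b=2\cosh\zeta$ and $y=e^{2\zeta}$. Consider the difference equation
\begin{equation}\label{lax}
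\phi_++\phi_-=b\,\phi/\rho\ .
\end{equation}
The Wronskian $[\phi,\chi]=\phi\chi_+-\phi_+\chi$ of two solutions has period one. Define $p(x)=p(x,y)$ by
\begin{equation}\label{jost}
p(x)=1-(1+y)\sum_{n\ge1}(1+y+\dots+y^{n-1})\,u(x+n)\,p(x+n)\ .
\end{equation}
Since $u$ and $u'$ decay exponentially, this can be solved by iteration for large $x$, and $p\to1$, $p'\to0$ as $x\to+\infty$. The solution extends to all $x$ by the recursion $p_-=(1+y)p/\rho-yp_+$. It is analytic in $y$ in a neighborhood of the closed unit disk. The functions $f(x)=e^{\zeta x}p(x)$ and $\widetilde f(x)=f(-x)$ solve (\ref{lax}).

\smallskip
\noindent{\em A second equation for $f$.} Let ${\cal D}\phi=\phi'-\frac{ab}4\rho(\phi_+-\phi_-)$. If $\phi$ solves (\ref{lax}), then so does ${\cal D}\phi$. To check this, let ${\cal L}\phi=\phi_++\phi_--b\phi/\rho$. By (\ref{lax}) and (\ref{wave}),
$${\cal L}\phi'=b\phi\,(1/\rho)'=-\frac{ab}2(\rho_+-\rho_-)\phi\ ,\qquad{\cal L}\big(\rho(\phi_+-\phi_-)\big)=-2(\rho_+-\rho_-)\phi\ .$$

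Let $\omega=\zeta-\frac a2\sinh2\zeta$. Then ${\cal D}f-\omega f$ solves (\ref{lax}) and is $o(|e^{\zeta x}|)$ as $x\to+\infty$. Its Wronskian with $f$ is therefore zero, so it is a multiple of $f$ on each coset of $\Z$, and the multiple must vanish. Thus ${\cal D}f=\omega f$, and by reflection ${\cal D}\widetilde f=-\omega\widetilde f$.

For a solution of (\ref{lax}), the equation ${\cal D}\phi=\omega\phi$ can be written as
\begin{equation}\label{ode}
\begin{pmatrix}\phi\\ \phi_+\end{pmatrix}'=\omega\begin{pmatrix}\phi\\ \phi_+\end{pmatrix}+\frac{ab}4\begin{pmatrix}-b&2\rho\\-2\rho_+&b\end{pmatrix}\begin{pmatrix}\phi\\ \phi_+\end{pmatrix}\ ,
\end{equation}
and the matrix has trace zero. Now fix $x$, and define
$$T(y)=\frac{[f,\widetilde f](x)}{e^{-\zeta}-e^{\zeta}}=\frac{p(x)p(-x-1)-y\,p(x+1)p(-x)}{1-y}\ .$$
This is analytic near the closed unit disk, except possibly for a pole at $y=1$.

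\smallskip
\noindent{\em The modulus of $T$ on the circle.} Let $\zeta=i\vartheta$ with $0<\vartheta<\pi$. Then $b$ is real and $\omega$ is imaginary. So the complex conjugate $\chi$ of $\widetilde f$ solves (\ref{lax}) and ${\cal D}\chi=\omega\chi$. By (\ref{ode}), $[f,\chi]'=2\omega[f,\chi]$. But $[f,\chi]$ has period one, and $2\omega=i(2\vartheta-a\sin2\vartheta)$ has modulus in $(0,2\pi)$. Hence $[f,\chi]=0$, and $\chi=cf$ on $x+\Z$ for some constant $c$.

Evaluating at $+\infty$ and $-\infty$ shows that $[f,\bar f]$ and $[\chi,\bar\chi]$ both have modulus $2\sin\vartheta$. So $|c|=1$, and $|[f,\widetilde f]|=|[f,\bar f]|=2\sin\vartheta$. That is, $|T|=1$ on the unit circle. In particular there is no pole at $y=1$, and $T$ is a finite Blaschke product.

\smallskip
\noindent{\em The zeros of $T$.} At $y=0$ the recursion reads $p_-=p/\rho$. Since $\rho$ is even,
\begin{equation}\label{T0}
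T(0)=\prod_{n\in\Z}\rho(x+n)^{-1}\ .
\end{equation}
This lies in $(0,1)$, because $\sum_nu(x+n)=a\int w>0$.

Suppose that $T(y)=0$ with $0<|y|<1$. Then $f=c\widetilde f$ on $x+\Z$ for some $c\neq0$, and this sequence is square summable. Multiplying (\ref{lax}) by $\bar f$ and summing shows that $b$ is real. So $y\in(0,1)$, and we may take $\zeta<0$, which makes $\omega$ real. By (\ref{ode}),
$$(f,f_+)(x+t)=c\,e^{2\omega t}(\widetilde f,\widetilde f_+)(x+t)\qquad\mbox{for all }t\ .$$
Taking $t=1$ forces $\omega=0$, which means that $\zeta=-\kappa$. Thus the only possible zero is $y_0=e^{-2\kappa}$.

\smallskip
\noindent{\em The trace formulas.} At $y=-1$, (\ref{jost}) gives $p=1$ and $\partial_yp(x)=-\sum_{n\ge1,\ n\ {\rm odd}}u(x+n)$. Hence
\begin{equation}\label{T1}
T(-1)=1\ ,\qquad T'(-1)=-\frac12\sum_{n\in\Z}u(x+n)\ .
\end{equation}
It follows that $T(y)=\big((y_0-y)/(1-y_0y)\big)^j$ for some integer $j$, and $j\ge1$ because $T(0)<1$. This function has $T(0)=e^{-2j\kappa}$ and $T'(-1)=-j\tanh\kappa$. Comparison with (\ref{T0}) and (\ref{T1}) proves the lemma. \qed

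\subsection{Proof of Theorem~\ref{thm4}}

Put $\e=1-a$, so that $\e\sim2\sqrt{E-2}$ as $E\downarrow2$. Let $R^2=\sigma^2/(2\e)$. For $d\le5$ we must show that
\begin{equation}\label{edge}
\Gamma(a)\sim\tfrac16K_d^3\,\e^3R^d\ .
\end{equation}

For the upper bound, take $w(x)=\e f(x/R)$, where $f\ge0$ is smooth with compact support. We have $h(s)=s^2/2-s^3/3+{\cal O}(s^4)$ and $\widehat J(\xi)=1-\sigma^2|\xi|^2/2+{\cal O}(|\xi|^4)$. So, locally uniformly in $t$,
$$\frac{\F_a(tw)}{\e^3R^d}\to\frac{t^2}2\big(\|f\|_2^2+\|\nabla f\|_2^2\big)-\frac{t^3}3\|f\|_3^3\ .$$
By unimodality the maxima converge as well. Optimizing over $f$ gives the upper bound in (\ref{edge}).

For the lower bound, in any dimension, it suffices by Lemma~\ref{ray}(a) to consider bounded $w\in{\cal N}_a$ of compact support. Put $\varphi=w^2/(1+w)$. For real $r<1$ and complex $\alpha_1,\alpha_2$, completing the square gives
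$$r|\alpha_1|^2\le|\alpha_1-\alpha_2|^2+\frac r{1-r}|\alpha_2|^2\ .$$
Apply this with $r=a\widehat J$ to the Fourier transforms of $w$ and $\varphi$, and use the constraint. The result is
\begin{equation}\label{BS}
Z:=\int\frac{w^3}{(1+w)^2}\le\ip\varphi{J\varphi}+\ip\varphi{G\varphi}\ ,\qquad\widehat G=\frac{\widehat J^{\,2}}{1-a\widehat J}\ge0\ .
\end{equation}
The kernel $G$ is bounded by $G(0)$. We have $G(0)\le C$ for $d\ge3$, and $G(0)\le C\e^{-1/2}$ for $d\le2$. Also, given $\eta>0$, for all small $\e$,
$$\widehat G(\xi)\le(1+\eta)\big(\e+\sigma^2|\xi|^2/2\big)^{-1}+C_\eta\ .$$

Slice $w$ at a level $\tau\le1$, and let $\varphi=\varphi_1+\varphi_2$ be the corresponding decomposition. Since $Z=\int\varphi^2/w$, we have $\|\varphi_1\|_2^2\le\tau Z$ and $\|\varphi_2\|_1^2\le\|w_>\|_1Z$. Let
$$\Xi=Z^{-1}\ip{\varphi_1}{(\e-\sigma^2\Delta/2)^{-1}\varphi_1}\ .$$
Use (\ref{young}) for the first term in (\ref{BS}), and the triangle inequality for the second. We obtain
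\begin{equation}\label{key}
1\le2\tau+2J(0)\|w_>\|_1+\Big(\big((1+\eta)\Xi+C_\eta\tau\big)^{1/2}+\big(G(0)\|w_>\|_1\big)^{1/2}\Big)^2\ .
\end{equation}
Recall also that $\F_a(w)=\int g(w)\ge\|w_\le\|_3^3/(6(1+\tau)^2)+c_\tau\|w_>\|_1$.

Let $d\le5$. By scaling and duality, the definition of $K_d$ gives $Z\,\Xi\le\|\varphi_1\|_{3/2}^2/(K_d\e R^{d/3})$. By H\"older's inequality, $\|\varphi_1\|_{3/2}^2\le\|w_\le\|_3Z$. In view of the upper bound, we may assume that $\F_a(w)\le C\e^{3-d/2}$. Then $\|w_>\|_1$ and $G(0)\|w_>\|_1$ tend to zero with $\e$. So (\ref{key}) gives
$$\liminf_{\e\to0}\frac{\|w_\le\|_3}{K_d\,\e R^{d/3}}\ge\frac{1-(2+C_\eta)\tau}{1+\eta}\ .$$
Letting $\tau\to0$ and then $\eta\to0$ proves (\ref{edge}).

Let $d\ge6$. The Sobolev and H\"older inequalities give
$$\Xi\le CZ^{-1}\|\varphi_1\|_{2d/(d+2)}^2\le C\|w_\le\|_{d/2}\le C\Big(\int w_\le^3\Big)^{2/d}\ ,$$
where the last step uses $d/2\ge3$ and $\tau\le1$. Take $\eta=1$, and fix $\tau$ with $(2+C_\eta)\tau<\frac12$. Then (\ref{key}) fails if $\F_a(w)$ is less than a positive constant independent of $\e$. Hence $\ell_\star>0$.

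The statements about $E_\ell$ follow from Lemma~\ref{ray}(c). \qed

\section{The shape problem}

The theorems determine the cost and the position of an outlier. They do not describe its eigenvector. The proof of Proposition~\ref{low} suggests that, in the critical regime with $E_\ell>2$, the squared entries of the top eigenvector, viewed on the scale $W$, converge to a translate of the normalized droplet of Theorem~\ref{thm2}. For the classical band matrix the limit would be the density $\frac\kappa2\cosh^{-2}(\kappa x)$. We have not proved this.

Two further ingredients seem to be needed. One is a stability statement for (\ref{Gamma}), to the effect that a ray whose maximum is close to $\Gamma(a)$ passes close to a translate of the droplet. This includes uniqueness of the droplet, which we do not know for general $J$. The other is a sharper form of Lemma~\ref{loc}, which at present controls only the eigenvalue and not the eigenvector.

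It would also be interesting to know for which $J$, $d$ and $E$ the atom in Theorem~\ref{thm2} is present. It would correspond to a positive fraction of the eigenvector living on a scale much smaller than the bandwidth.

\begin{thebibliography}{99}\small

\bibitem{ADK} J. Alt, R. Ducatez and A. Knowles, Extremal eigenvalues of critical Erd\H os--R\'enyi graphs, Ann. Probab. {\bf 49} (2021).

\bibitem{ASTY} D. J. Altschuler, P. O. Santos, K. Tikhomirov and P. Youssef, On spectral outliers of inhomogeneous symmetric random matrices, arXiv preprint (2024).

\bibitem{BvH} A. S. Bandeira and R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, Ann. Probab. {\bf 44} (2016).

\bibitem{BDG} G. Ben Arous, A. Dembo and A. Guionnet, Aging of spherical spin glasses, Probab. Theory Related Fields {\bf 120} (2001).

\bibitem{BN} F. Benaych-Georges and R. R. Nadakuditi, The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices, Adv. Math. {\bf 227} (2011).

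\bibitem{BMP} L. V. Bogachev, S. A. Molchanov and L. A. Pastur, On the level density of random band matrices, Math. Notes {\bf 50} (1991).

\bibitem{Ca} J. L. Cardy, Electron localisation in disordered systems and classical solutions in Ginzburg--Landau field theory, J. Phys. C {\bf 11} (1978).

\bibitem{CCELM} E. A. Carlen, M. C. Carvalho, R. Esposito, J. L. Lebowitz and R. Marra, Droplet minimizers for the Gates-Lebowitz-Penrose free energy functional, Nonlinearity {\bf 22} (2009).

\bibitem{DGH} R. Ducatez, A. Guionnet and J. Husson, Large deviation principle for the largest eigenvalue of random matrices with a variance profile, arXiv preprint (2024).

\bibitem{Fl} H. Flaschka, On the Toda lattice II: Inverse-scattering solution, Progr. Theoret. Phys. {\bf 51} (1974).

\bibitem{GH} A. Guionnet and J. Husson, Large deviations for the largest eigenvalue of Rademacher matrices, Ann. Probab. {\bf 48} (2020).

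\bibitem{GZ} A. Guionnet and O. Zeitouni, Concentration of the spectral measure for large matrices, Electron. Comm. Probab. {\bf 5} (2000).

\bibitem{Hu} J. Husson, Large deviations for the largest eigenvalue of matrices with variance profiles, Electron. J. Probab. {\bf 27} (2022).

\bibitem{KvM} M. Kac and P. van Moerbeke, On an explicitly soluble system of nonlinear differential equations related to certain Toda lattices, Adv. Math. {\bf 16} (1975).

\bibitem{Kh} O. Khorunzhiy, Estimates for moments of random matrices with Gaussian elements, S\'eminaire de Probabilit\'es XLI, Springer (2008).

\bibitem{La} R. Lata\l a, Some estimates of norms of random matrices, Proc. Amer. Math. Soc. {\bf 133} (2005).

\bibitem{Le} M. Ledoux, {\em The Concentration of Measure Phenomenon}, Amer. Math. Soc. (2001).

\bibitem{LL} E. H. Lieb and M. Loss, {\em Analysis}, second edition, Amer. Math. Soc. (2001).

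\bibitem{LZ} D.-Z. Liu and G. Zou, Edge statistics for random band matrices, arXiv preprint (2024).

\bibitem{Ne} Z. Nehari, On a class of nonlinear second-order differential equations, Trans. Amer. Math. Soc. {\bf 95} (1960).

\bibitem{Si} P. G. Silvestrov, Summing graphs for random band matrices, Phys. Rev. E {\bf 55} (1997).

\bibitem{So} S. Sodin, The spectral edge of some random band matrices, Ann. of Math. {\bf 172} (2010).

\bibitem{TY} K. Tikhomirov and P. Youssef, Outliers in spectrum of sparse Wigner matrices, Random Structures Algorithms {\bf 58} (2021).

\end{thebibliography}

\end{document}
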